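\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathrm P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\oo}{\mathbf o}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cp}{\mathrm{cap}}

\title{On the susceptibility of the frog model\\ on an arbitrary finite network}
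\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the frog model, sleeping particles are woken by active ones, and each active particle performs a random walk for a fixed lifespan. The susceptibility is the least lifespan for which every vertex gets visited. We determine its expectation up to a universal constant factor for every finite reversible Markov chain, when the particles form a stationary Poisson process with any mean size $m\ge1$. This includes every connected regular graph. The answer is the first time at which $m$ exceeds the sum of two deterministic quantities: the squared expected maximum of a massive Gaussian free field, and a bottleneck term which counts disjoint traps. The susceptibility is always comparable to the time at which the traces of the walks, with all particles awake from the start, form a connected spanning graph. We also show that it has no phase transition: halving the density increases it by at most a universal factor.
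\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{frog model} is a system of random walks which serves as a simple model of an epidemic or a rumor. A particle sleeps at its vertex until an active particle arrives there. It then walks for $t$ steps, waking the particles on its way, and disappears. On a finite graph there is a least lifespan $t$ for which every vertex is eventually visited. This is the \emph{susceptibility}, studied by Hermon \cite{H} for trees and by Benjamini, Fontes, Hermon and Machado \cite{BFHM} for cycles, tori and expanders.

For tori, \cite{BFHM} relates the susceptibility to the time the particles would need to cover the graph if they all started at once, and conjectures the same relation for vertex-transitive graphs. The same paper gives regular graphs on which bottlenecks make the susceptibility much larger. This leaves the question of what governs the susceptibility in general. We show that covering and bottlenecks are the only two mechanisms, and we give a formula which is accurate up to a universal constant on every network. Ding, Lee and Peres \cite{DLP} found such a formula for the cover time of one walk, and their theorem is essentially the case $m=1$ of ours.

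\medskip

Let $P$ be an irreducible transition matrix on a finite set $V$ with $|V|\ge2$, reversible with respect to the probability measure $\pi$. For $m>0$, place independent $\Pois(m\pi(x))$ numbers of particles at the vertices $x\in V$. One more particle, the \emph{planted} one, is placed at an origin $\oo$, and only the particles at $\oo$ are active initially. The particles move according to $P$. We write $\PP_{m,\oo}$ for the law of the model, and $\PP_{m,\pi}$ when the origin is sampled from $\pi$. For simple random walk on a regular graph and $m=\lambda|V|$, this is the model of \cite{BFHM} with density $\lambda$.

Let $\cS$ be the susceptibility. Two other times are defined by letting all particles walk, whether or not they have been woken. The \emph{cover time} $\cD$ is the least $t$ such that their first $t$ steps visit all of $V$. The \emph{connectivity time} $\cC$ is the least $t$ such that the edges crossed in these steps form a connected graph with vertex set $V$. Clearly
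\[
\cD\le\cC\le\cS .
\]
The time $\cC$ ignores the main constraint of the epidemic, namely that a walk can only be used once its starting point has been reached. We shall see that this constraint never costs more than a constant factor.

\subsection{Organization of the paper}

The results are stated in \S\ref{s:results}. In \S\ref{s:pro} we review earlier work, fix notation and give two examples. In \S\ref{s:aux} we collect tools concerning Gaussian fields, cover times and percolation. Theorem \ref{t:doubling} is proved in \S\ref{s:doubling}. The lower and upper bounds of Theorem \ref{t:main} are proved in \S\ref{s:lower} and \S\ref{s:upper}. The appendix contains the proof of Corollary \ref{c:cover}.

\section{Main results}\label{s:results}

\subsection{A formula for the susceptibility}

For an integer $t\ge1$ let
\[
R_t:=(I+t(I-P))^{-1},\qquad r_t(x,y):=R_t(x,y)/\pi(y).
\]
Thus $R_t(x,\cdot)$ is the law of the walk from $x$ after an independent geometric number of steps with mean $t$. The centered Gaussian field $(\eta^t_x)_{x\in V}$ with covariance $r_t$ is a massive Gaussian free field. Set
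\[
M(t):=\Big(\E\max_{x\in V}\eta^t_x\Big)^2 .
\]
The \emph{flux} out of $A\subseteq V$ is $\Phi_t(A):=\sum_{x\in A}\pi(x)R_t(x,A^c)$. We call a nonempty set $A$ a \emph{$t$-trap} if $\Phi_t(A)\le\pi(A)/8$. Set
\[
B(t):=\max\Big\{\frac{\log k}{\max_{i\le k}\Phi_t(A_i)}\ :\ k\ge2,\ A_1,\dots,A_k\text{ are disjoint $t$-traps}\Big\},
\]
with $B(t):=0$ if there are no two disjoint $t$-traps. Finally, let
\[
F(t):=M(t)+B(t),\qquad t_*(m):=\min\{t\ge1:F(t)\le m\}.
\]

\begin{maintheorem}\label{t:main}
There exist absolute constants $c,C>0$ such that for every finite irreducible reversible chain and every $m\ge1$,
\[
c\,t_*(m)\le\E_{m,\pi}[\cC]\le\E_{m,\pi}[\cS]\le\max_{\oo\in V}\E_{m,\oo}[\cS]\le C\,t_*(m).
\]
More precisely,
\begin{align}
\PP_{m,\pi}[\cC\ge c\,t_*(m)]&\ge1/4&&\text{for all }m\ge1,\label{e:lower}\\
\PP_{m,\oo}[\cS>u\,t_*(m)]&\le C\exp(-u^c)&&\text{for all }m>0,\ \oo\in V,\ u\ge1.\label{e:upper}
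\end{align}
\end{maintheorem}

No assumption is made on degrees, symmetry or expansion, and $m$ may depend on the chain in any way.

\begin{rem}
As with the cover time of one walk, the lower bound cannot hold for every origin. On the lollipop graph with $n$ vertices, $t_*(1)$ is of order $n^3$, but a particle planted at the end of the path covers the graph in time of order $n^2$. The theorem determines the order of $\cS$ only. It does not address the concentration conjecture of \cite[\S2.4]{BFHM}.
\end{rem}

\subsection{Absence of a phase transition}

In \cite[\S3.2]{BFHM} it is predicted that the susceptibility has no phase transition in the density on any natural family of graphs. We prove this for all reversible chains.

\begin{maintheorem}\label{t:doubling}
There exists an absolute constant $K\in\mathbb N$ such that $F(Kt)\le F(t)/2$ for every finite irreducible reversible chain and every $t\ge1$. Hence $t_*(m)$ is finite and $t_*(m/2)\le Kt_*(m)$ for all $m>0$.
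\end{maintheorem}

By Theorem \ref{t:main}, it follows that $\E_{m,\pi}[\cS]\le C\,\E_{2m,\pi}[\cS]$ for all $m\ge1$. The corresponding statement fails for $\cD$ (see the two-clique example in \cite{HS}). It also fails for the time that immortal frogs need to cover a tree \cite{HJJ}.

Since $\cS$ is monotone in the set of particles, Theorem \ref{t:main} remains true for any Poisson intensity within a bounded factor of $m\pi$, with constants depending on that factor. This covers the model with $\Pois(\lambda)$ particles per site on every graph whose largest and smallest degrees have bounded ratio. Some restriction of this kind is needed (Example \ref{ex:2}).

\subsection{Evaluating the formula}

The following corollary illustrates how $M$ and $B$ can be compared and estimated.

\begin{cor}\label{c:cover}
Consider simple random walk on a connected graph $G=(V,E)$ with $n$ vertices. Let $a\ge1$ be the ratio of its average degree to its edge-connectivity. Then $B(t)\le CaM(t)$ for all $t$, and
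\[
\max_\oo\E_{m,\oo}[\cS]\le Ca^C\,(1+\E_{m,\pi}[\cD])\quad(m\ge1),\qquad
t_*(m)\le C\Big(1+\frac{|E|\log n}{m}\Big)^2\quad(m>0).
\]
\end{cor}

Vertex-transitive graphs have $a=1$ \cite[Lemma 3.3.3]{GR}, so the first bound contains the comparison with the cover time proposed in \cite[\S2.4]{BFHM}. Taking $m=2\lambda|E|/\Delta$, where $\Delta$ is the maximal degree, the second bound and \eqref{e:upper} give the polylogarithmic estimate proposed there.

\section{Propaedeutics}\label{s:pro}

\subsection{Review of earlier work}

General lower bounds on $\cS$ for regular graphs, in terms of return probabilities, appear in \cite{H,BFHM}. The upper bounds in those papers use the geometry of the particular graph. Benjamini and Hermon \cite{BH} obtained a general polylogarithmic bound for a related undirected model by merging clusters. On infinite transitive graphs, the model with finite lifespan is studied in \cite{ADHS,MK}. Hartarsky, Severo and Teixeira \cite{HST} recently proved strong connection estimates for independent percolation on weighted graphs under an isoperimetric hypothesis. In our problem the connections are directed and dependent, and there is no such hypothesis.

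We use several known ideas. The comparison of reachability through avoidance probabilities (Lemma \ref{l:compare}(i)) is due to Kuulasmaa \cite{Ku}. Versions for the frog model appear in \cite{JJ} and \cite[Theorem B]{MK}. The passage from directed to undirected connections (Lemma \ref{l:compare}(ii)) follows McDiarmid \cite{McD}. Lemma \ref{l:components} uses the strong components of Bencz\'ur and Karger \cite{BK}. The auxiliary network and the truncation in Proposition \ref{p:cover} are those of Hermon and Sousi \cite{HS}, who anticipated a statement of that form.

We also rely on two theorems. Consider a finite connected network with conductances $c_{xy}$, and put $c_x:=\sum_yc_{xy}$. Its Gaussian free field $\psi$ pinned at $z$ has $\psi_z=0$ and density proportional to $\exp(-\frac12\sum_{\{x,y\}}c_{xy}(\psi_x-\psi_y)^2)$.

\begin{atheorem}[\cite{DLP}, Theorem 1.9]\label{t:DLP}
The expected cover time $t_{\mathrm{cov}}$ of the walk on the network, from the worst starting point, is within absolute constant factors of $(\sum_xc_x)(\E\max_x\psi_x)^2$.
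\end{atheorem}

\begin{atheorem}[Generalized second Ray--Knight theorem \cite{EKMRS}]\label{t:RK}
Run the walk from $z$ with mean one exponential holding times, until it has spent time $uc_z$ at $z$. Let $c_xL_x$ be the time spent at $x$. If $\psi$ is independent of the walk, then $(L_x+\frac12\psi_x^2)_x$ has the same law as $(\frac12(\psi_x+\sqrt{2u})^2)_x$.
\end{atheorem}

\subsection{Notation}

The letters $c,C$ denote positive absolute constants which may change from line to line. We write $\Pr_x$ for the law of the walk $(X_s)$ from $x$, and $T_A:=\inf\{s\ge0:X_s\in A\}$. The norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$ are those of $L^2(\pi)$, and
\[
\cE(f):=\langle f,(I-P)f\rangle,\qquad\|f\|_t^2:=\|f\|^2+t\cE(f),\qquad\Cp_t(x):=1/r_t(x,x).
\]
Let $0=\gamma_1<\gamma_2\le\cdots$ be the eigenvalues of $I-P$, with orthonormal eigenfunctions $\phi_i$. Then $\eta^t=\sum_i(1+t\gamma_i)^{-1/2}Z_i\phi_i$ with independent standard Gaussians $Z_i$. The spectral decomposition gives
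\begin{gather}
\|r_t(\cdot,x)\|_t^2=r_t(x,x),\qquad\Var(\eta^t_x-\eta^t_y)=\max_{f\ne0}\frac{(f(x)-f(y))^2}{\|f\|_t^2},\label{e:rkhs}\\
\Phi_t(A)=\Phi_t(A^c)=\langle\one_A,(I-R_t)\one_A\rangle=\|R_t\one_A-\one_A\|^2+t\cE(R_t\one_A).\label{e:flux}
\end{gather}
Let $\zeta$ be independent of the walk with $\Pr[\zeta\ge s]=(t/(t+1))^s$ for $s\ge0$. Then $R_t(x,y)=\Pr_x[X_\zeta=y]$ and $\Pr[\zeta\ge t]\ge1/e$. By the strong Markov property,
\begin{equation}\label{e:diag}
r_t(x,y)=r_t(y,x)\le r_t(x,x),\qquad\text{and so}\qquad R_t(x,A)\le\pi(A)/\Cp_t(x).
\end{equation}

We use the Sudakov--Fernique inequality and Sudakov's minoration \cite[\S3.3]{LT}. The latter says that if $k\ge2$ coordinates of a centered Gaussian field have pairwise differences of variance at least $\sigma^2$, then its expected maximum is at least $c\sigma\sqrt{\log k}$.

\subsection{A formal construction of the model}

Give each particle an independent infinite trajectory. For a lifespan $t$, draw an arrow from a particle $x$ to a particle $y$ if the trajectory of $x$ visits the initial position of $y$ at one of the times $0,\dots,t$. The woken particles are those reachable from the planted one. Then $\cS$ is the least $t$ for which the first $t$ steps of the woken particles visit all of $V$. In particular, $\cS\le t$ whenever all particles are woken and $\cD\le t$.

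\subsection{Examples}

\begin{ex}
The term $B$ cannot be omitted. Join two complete graphs on $n$ vertices by one edge and take $m=n$. Then $\cD$ is of order $\log n$. But each clique has flux at most $t/n^2$, so $B(t)\ge cn^2/t$ for $t\le cn^2$, and $t_*(m)\ge cn$.
\end{ex}

\begin{ex}\label{ex:2}
Stationarity cannot be omitted. Join complete graphs on $n$ and $n^2$ vertices by one edge, place $\Pois(1)$ particles at every vertex, and take $\oo$ in the larger clique. The particles of the smaller clique cross the bridge in time of order $n$, while those of the larger clique need time of order $n^2$. So $\cC$ is typically of order $n$, and $\cS$ is typically of order at least $n^2$.
\end{ex}

\section{Auxiliary results}\label{s:aux}

\subsection{Capacities and fluxes}

\begin{lem}\label{l:cap}
For all $t\ge1$, $x\in V$ and $s>0$,
\[
r_t(x,x)\le1+7M(t),\qquad\pi\{v:\Cp_t(v)\le s\}\le4s\,e^{CsM(t)} .
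\]
\end{lem}

\begin{proof}
Considering the maximum over two points gives $\Var(\eta^t_x-\eta^t_y)\le7M(t)$. The average of this variance over $y\sim\pi$ is $r_t(x,x)-2+\operatorname{tr}R_t\ge r_t(x,x)-1$. This proves the first bound.

For the second, repeatedly pick a point $v$ from what remains of $\{\Cp_t\le s\}$, and delete all $w$ with $r_t(v,w)>r_t(v,v)/4$, including $v$. Since $\sum_w\pi(w)r_t(v,w)=1$, each step deletes mass at most $4s$. If $w$ is picked after $v$, then $\Var(\eta^t_v-\eta^t_w)\ge r_t(v,v)/2\ge1/(2s)$. By Sudakov's minoration there are at most $e^{CsM(t)}$ steps.
\end{proof}

\begin{lem}\label{l:gap}
For all $t,T\ge1$,
\[
M(T)\le C(1+B(t))^2\,\frac tT\,M(t),\qquad t_{\mathrm{cov}}\le C(1+B(t))^2\,tM(t),
\]
where $t_{\mathrm{cov}}$ refers to the chain $P$.
\end{lem}

\begin{proof}
The spectral gap of $R_t$ is at most $t\gamma_2$. By Cheeger's inequality \cite[Chapter 13]{LP} there is a nonempty $A$ with $\pi(A)\le1/2$ and $\Phi_t(A)\le\sqrt{2t\gamma_2}\,\pi(A)$. If $t\gamma_2\le1/128$, then $A$ and $A^c$ are $t$-traps, and $B(t)^2\ge1/(2t\gamma_2)$. So in all cases $\theta:=t+1/\gamma_2\le Ct(1+B(t))^2$.

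For $i\ge2$ we have
\[
\frac T{1+T\gamma_i}\le\frac1{\gamma_i}\le\frac\theta{1+t\gamma_i}.
\]
The three expressions are the spectral weights in the increment variances of $\sqrt T\eta^T$, of the free field with conductances $\pi(x)P(x,y)$, and of $\sqrt\theta\eta^t$. Both claims follow from the Sudakov--Fernique inequality and Theorem \ref{t:DLP}.
\end{proof}

\begin{lem}\label{l:sweep}
Let $T\ge t$, $A\subseteq V$ and $f:V\to\mathbb R$ satisfy $\|f-\one_A\|^2+T\cE(f)\le s$. Then each of the intervals $[\frac14,\frac12]$ and $[\frac12,\frac34]$ contains a level $\ell$ with $\Phi_t(\{f>\ell\})\le56s\sqrt{t/T}$.
\end{lem}

\begin{proof}
Let $X\sim\pi$, $Y\sim R_t(X,\cdot)$ and $\Delta:=|f(X)-f(Y)|$. Then $\E\Delta^2=2\langle f,(I-R_t)f\rangle\le2t\cE(f)\le2st/T$. If a point of $[\frac14,\frac34]$ lies between $f(X)$ and $f(Y)$, then $|f-\one_A|(X)+\Delta\ge\frac14$. Therefore
\[
\int_{1/4}^{3/4}\Phi_t(\{f>\ell\})\,d\ell\le4\,\E\big[\Delta\big(|f-\one_A|(X)+\Delta\big)\big]\le14s\sqrt{t/T},
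\]
by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Cover time by multiple random walks}

An \emph{$(m,t)$-cloud} consists of a $\Pois(m)$ number of independent walks of $t$ steps, each started from $\pi$.

\begin{prop}\label{p:cover}
\begin{itemize}
\item[(i)] If an $(m,t)$-cloud covers $V$ with probability at least $1/2$, then $M(t)\le Cm$.
\item[(ii)] If $m\ge C(1+M(t))$, then an $(m,2t)$-cloud covers $V$ with probability at least $3/4$.
\end{itemize}
\end{prop}

\begin{proof}
Add a vertex $\partial$ and consider the conductances $c_{xy}=t\pi(x)P(x,y)$ and $c_{x\partial}=\pi(x)$. Their total $\sum c_x$ is $t+2$, and $c_\partial=1$. The free field pinned at $\partial$ is $\eta^t$. An excursion from $\partial$ is a walk of $\zeta$ steps started from $\pi$.

(i) The hypothesis forces $m\ge\log2$. A batch of $\Pois(em)$ excursions contains an $(m,t)$-cloud, so it covers $V$ with probability at least $1/2$. By Wald's identity, the expected cover time of the network is at most $t+1+2em(t+2)$. Now apply Theorem \ref{t:DLP}.

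(ii) Let $\epsilon:=\PP[\max|\eta^t|>\sqrt m/10]$. We have $\max|\eta^t|\le|\eta^t_x|+\max\eta^t-\min\eta^t$ for any $x$. So Lemma \ref{l:cap} and Markov's inequality give $\epsilon\le1/12$ when $C$ is large.

Let $L$ be the local times of Theorem \ref{t:RK} at level $u=m$. They are generated by $\Pois(m)$ excursions. With probability at least $1-2\epsilon$,
\[
\min_xL_x\ge\tfrac12\big((\sqrt2-0.1)^2-0.01\big)m>0.8m .
\]
Let $L'$ be the contribution of the steps numbered $2t$ or more in each excursion. By stationarity and memorylessness, $L'$ is distributed as the local times at level $m(t/(t+1))^{2t}\le m/4$. So $\max_xL'_x\le\frac12(\sqrt{1/2}+0.1)^2m<0.4m$ with probability at least $1-\epsilon$. When both events occur, every vertex is visited during the first $2t$ steps of some excursion.
\end{proof}

\subsection{Percolation}

Let $\Xi$ be a finite set. Suppose that each $x\in\Xi$ sends arrows to a random set $N_x\subseteq\Xi$, these sets being independent. Additional deterministic arrows are allowed. For $\Omega\subseteq\Xi$ we write $\Omega\to y$ if a directed path, possibly of length zero, leads from $\Omega$ to $y$. A \emph{hyperedge} is a subset of $\Xi$ whose members are all joined to each other in both directions.

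\begin{lem}\label{l:compare}
Neither of the following operations decreases $\PP[\Omega\not\to y]$.
\begin{itemize}
\item[(i)] Replacing the $N_x$ by independent sets $N'_x$ such that $\PP[N_x\cap D=\emptyset]\le\PP[N'_x\cap D=\emptyset]$ for all $x$ and all $D\not\ni x$.
\item[(ii)] Replacing the $N_x$ by a Poisson process of hyperedges with intensity $\Lambda$, provided that for all $x$ and all $D\not\ni x$,
\[
\PP[N_x\cap D=\emptyset]\le\exp\big(-\Lambda\{e:x\in e,\ e\cap D\ne\emptyset\}\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Replace one set $N_x$ at a time, conditioning on all other arrows. If these other arrows lead from $\Omega$ to $y$, or do not lead from $\Omega$ to $x$, then $N_x$ is irrelevant. Otherwise let $D\not\ni x$ be the set of points from which they lead to $y$. Then $\Omega\to y$ if and only if $N_x$ meets $D$.

(ii) By (i) we may assume that $N_x$ is the union of a private Poisson process of sets containing $x$, with intensity $\Lambda$. Explore the points reachable from $\Omega$ in the hyperedge model one at a time. When $x$ is processed, follow its deterministic arrows, and reveal the hyperedges which contain $x$ and no previously processed point. These are independent of the past, so they can be taken from the private process of $x$. In this coupling, every point reached in the hyperedge model is reached in the directed model.
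\end{proof}

\begin{lem}\label{l:components}
Consider a finite nonempty graph with edge weights $w\ge0$, and open each edge $e$ independently with probability $1-e^{-w(e)}$. Let $J$ be the number of open components. Let $n(L)$ be the largest number of disjoint nonempty vertex sets, each with edge boundary of weight at most $L$. Then
\[
\E[J-1]\le2(n(4)-1)+2\sum_{L\in\{1,2,4,\dots\}}(n(8L)-1)\,e^{-L/2}.
\]
\end{lem}

\begin{proof}
We build nested partitions $\cP_1,\cP_2,\cP_4,\dots$ of the vertices. To obtain $\cP_L$, start from the preceding partition (the trivial one if $L=1$), and keep splitting a part in two as long as some part has an internal cut of weight less than $L$. The boundaries of the parts of $\cP_L$ have total weight at most $2L(|\cP_L|-1)$. Hence at least $(|\cP_L|+1)/2$ parts have boundary at most $4L$, and
\begin{equation}\label{e:parts}
|\cP_L|-1\le2(n(4L)-1).
\end{equation}

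Take $A\in\cP_L$ and contract the $N_A$ parts of $\cP_{2L}$ inside it. Every cut of the resulting graph has weight at least $L$. Open its edges at independent exponential times with rates $w$. While there are $j\ge2$ components, mergers occur at rate at least $jL/2$. So the number $J_A$ of components at time $1$ satisfies $\E[J_A-1]\le(N_A-1)e^{-L/2}$. Also $\sum_{A\in\cP_L}(N_A-1)\le|\cP_{2L}|-1$.

For large $L$ all parts are singletons. By downward induction on $L$, the open graph can be made connected by adding $J_A-1$ edges for each $L$ and $A\in\cP_L$, and then $|\cP_1|-1$ more. The number of added edges is at least $J-1$. Take expectations and use \eqref{e:parts}.
\end{proof}

\section{Longer lifespans -- Proof of Theorem \ref{t:doubling}}\label{s:doubling}

The function $M$ need not decay by itself, because a walk confined to a trap gains little from extra time. We show that this is the only obstruction, so that the sum $M+B$ does decay.

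\begin{lem}\label{l:Bdecay}
If $T\ge112^2t$, then $B(T)\le56\sqrt{t/T}\,B(t)$.
\end{lem}

\begin{proof}
Let $A_1,\dots,A_k$ be disjoint $T$-traps and $f_i:=R_T\one_{A_i}$. By \eqref{e:flux} and Lemma \ref{l:sweep} there are sets $A_i'=\{f_i>\ell_i\}$, with $\ell_i\in[\frac12,\frac34]$, such that $\Phi_t(A_i')\le56\sqrt{t/T}\,\Phi_T(A_i)$. They are disjoint because $\sum_if_i\le1$. By Markov's inequality $\pi(A_i\setminus A_i')\le4\Phi_T(A_i)$. Hence $\pi(A_i')\ge4\Phi_T(A_i)\ge8\Phi_t(A_i')$, and the $A_i'$ are $t$-traps.
\end{proof}

\begin{lem}\label{l:capgrowth}
There is an absolute constant $C_1$ with the following property. For each $\delta\in(0,1)$ there is $K_\delta$ such that if $T\ge K_\delta t$ and $F:=F(t)\ge4/\delta$, then
\[
\min_v\Cp_T(v)>\frac1{10\delta F},\qquad\pi\{\Cp_T\le s\}\le132\,s\,e^{C_1\delta Fs}\quad\text{for all }s>0 .
\]
\end{lem}

\begin{proof}
Choose $K_\delta$ so that $56\sqrt{t/T}\le\delta/128$. Then also $t/(\delta T)\le1/16$. Fix $s>0$ and let
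\[
V_s:=\{v:\Cp_T(v)\le s,\ \Cp_t(v)>\delta s\}.
\]
We claim that for each $v\in V_s$ there is a set $A_v$ with
\begin{equation}\label{e:Av}
\pi(A_v)\le16s,\qquad\Phi_t(A_v)\le\delta s/128,\qquad R_t(v,A_v)\ge1/2 .
\end{equation}
Let $f:=r_T(\cdot,v)/r_T(v,v)$. Then $0\le f\le1$, $f(v)=1$ and $\|f\|_T^2\le s$. Lemma \ref{l:sweep}, with $A=\emptyset$, gives $A_v=\{f>\ell\}$ with $\ell\in[\frac14,\frac12]$ which has the first two properties. Expanding $f$ in eigenfunctions and applying the Cauchy--Schwarz inequality,
\[
(f(v)-R_tf(v))^2\le r_t(v,v)\,t\cE(f)\le\frac t{\delta T}\le\frac1{16}.
\]
So $R_tf(v)\ge3/4$. Since $f\le1/2$ outside $A_v$, the third property follows.

Now take $s=1/(10\delta F)\le1/40$. By Lemma \ref{l:cap}, $\Cp_t\ge1/(8F)>\delta s$ everywhere. If $\Cp_T(v)\le s$, then $v\in V_s$, and $\delta s/2\le\pi(A_v)\le1/2$ by \eqref{e:diag} and \eqref{e:Av}. Thus $A_v$ and $A_v^c$ are $t$-traps with flux at most $1/(1280F)$. This gives $B(t)>F$, which is impossible. The first assertion follows.

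For general $s$, pick $v_1,v_2,\ldots\in V_s$ successively, for as long as possible, so that $R_t(v_j,Y_{j-1})\le1/4$, where $Y_j:=A_{v_1}\cup\dots\cup A_{v_j}$. The sets $D_j:=A_{v_j}\setminus Y_{j-1}$ are disjoint. They satisfy $R_t(v_j,D_j)\ge1/4$, so $\pi(D_j)\ge\delta s/4$ by \eqref{e:diag}. Suppose the procedure stops after $k$ steps.

A pair $x\in D_j$, $y\notin D_j$ is separated either by $A_{v_j}$, or by $A_{v_i}$ where $y\in D_i$ and $i<j$. Therefore $\sum_j\Phi_t(D_j)\le2\sum_j\Phi_t(A_{v_j})\le k\delta s/64$. At least $k/2$ of the $D_j$ thus have flux at most $\delta s/32$, and these are $t$-traps. By the definition of $B$, we get $k\le2e^{\delta sB(t)}$.

Every $v\in V_s$ has $R_t(v,Y_k)>1/4$, so $\pi(V_s)\le4\pi(Y_k)\le64ks$. Adding the bound $\pi\{\Cp_t\le\delta s\}\le4s\,e^{C\delta sM(t)}$ of Lemma \ref{l:cap} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:doubling}]
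Write $T=Kt$ and $F=F(t)$. By Lemma \ref{l:Bdecay} it suffices to show that $M(T)\le F/4$ for large $K$. Let $\delta$ be a small absolute constant, chosen below. If $F<4/\delta$, the claim follows from Lemma \ref{l:gap}. So assume $F\ge4/\delta$ and $K\ge\max\{K_\delta,32\}$.

For every $\gamma\ge0$,
\[
\frac1{1+T\gamma}\le\frac1{16}\cdot\frac1{1+t\gamma}+\frac{32^2}{(1+T\gamma)^3}.
\]
Indeed, the second term suffices if $1+T\gamma\le32$, and the first suffices otherwise. The field $R_T\eta^T$ has spectral weights $(1+T\gamma_i)^{-3}$. So the Sudakov--Fernique inequality gives
\begin{equation}\label{e:split}
\sqrt{M(T)}\le\tfrac14\sqrt F+32\,\E\max_vR_T\eta^T(v).
\end{equation}
By \eqref{e:diag}, for any $b>0$ we have $\max_vR_T\eta^T(v)\le b+\sum_x\pi(x)r_T(x,x)(\eta^T_x-b)_+$. Hence
\[
\E\max_vR_T\eta^T(v)\le b+\sum_x\pi(x)\,\Cp_T(x)^{-3/2}e^{-b^2\Cp_T(x)/2}.
\]
Take $b^2=4C_1\delta F$. By Lemma \ref{l:capgrowth}, the vertices with $s<\Cp_T\le2s$ contribute at most $264s^{-1/2}$ to the sum, and it is enough to consider $s=2^j/(10\delta F)$ with $j\ge0$. The right side is therefore at most $C\sqrt{\delta F}$. For small $\delta$, \eqref{e:split} gives $M(T)\le F/4$.
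\end{proof}

\section{Proof of the lower bound of Theorem \ref{t:main}}\label{s:lower}

\begin{prop}\label{p:traps}
If the traces of an $(m,t)$-cloud form a connected graph on $V$ with probability at least $1/2$, then $B(t)\le Cm$.
\end{prop}

\begin{proof}
Let $A_1,\dots,A_k$ be disjoint $t$-traps with fluxes at most $s$, where $k\ge2$. Put $f_i:=R_t\one_{A_i}$ and $D_i:=\{f_i>1/2\}$. The sets $D_i$ are disjoint and nonempty. Since $\Pr[\zeta\ge t]\ge1/e$, the strong Markov property gives
\begin{equation}\label{e:hitD}
\Pr_x[T_{D_i}\le t]\le2ef_i(x),\qquad\Pr_x[T_{D_i^c}\le t]\le2e(1-f_i(x)).
\end{equation}
Let $\sigma_i$ be the first time by which a walk has visited both $D_i$ and $D_i^c$. We say that the walk \emph{crosses} $D_i$ if $\sigma_i\le t$. Let $b_{ij}$ be the expected number of walks in the cloud which cross both $D_i$ and $D_j$. Applying the first bound in \eqref{e:hitD} for $x\notin A_i$ and the second for $x\in A_i$, we get $b_{ii}\le L:=4ems$.

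If $\sigma_i\le\sigma_j\le t$, then the walk visits $D_j$ at some time in $[\sigma_i-1,t]$. Since $\sum_jf_j\le1$, \eqref{e:hitD} shows that given the walk up to time $\sigma_i$, the expected number of such $j$ is at most $1+2e$. Hence $\sum_{i,j}b_{ij}\le2(1+2e)kL\le13kL$.

Let $Y:=\sum_ie^{b_{ii}}\one\{\text{no walk crosses }D_i\}$. Then $\E Y=k$ and
\[
\Var Y=\sum_{i,j}(e^{b_{ij}}-1)\le13kLe^L .
\]
Connectivity forces $Y=0$. So Chebyshev's inequality gives $1/2\le13Le^L/k$. Thus $k\le e^{27L}$, that is, $\log k\le Cms$.
\end{proof}

\begin{proof}[Proof of \eqref{e:lower}]
Let $t$ be the least integer with $\PP_{m,\pi}[\cC\le t]\ge3/4$. Then $t\ge1$ and $\PP_{m,\pi}[\cC\ge t]>1/4$. Replace the planted particle by a $\Pois(2)$ number of stationary particles. This number is nonzero with probability more than $2/3$. So the traces of an $(m+2,t)$-cloud form a connected graph on $V$ with probability at least $1/2$. Propositions \ref{p:cover}(i) and \ref{p:traps} give $F(t)\le Cm$. A bounded number of applications of Theorem \ref{t:doubling} gives $t_*(m)\le Ct$.
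\end{proof}

\section{Proof of the upper bound of Theorem \ref{t:main}}\label{s:upper}

\subsection{Reducing the upper bound to waking all particles}

\begin{prop}\label{p:wake}
There exist absolute constants $\rho_0$ and $j_0\in\mathbb N$ such that if $m\ge\rho_0(1+F(t))$, then for every origin, the frog model with lifespan $3j_0t$ wakes all particles with probability at least $3/4$.
\end{prop}

\begin{proof}[Proof of \eqref{e:upper} given Proposition \ref{p:wake}]
We may take $\rho_0$ larger than the constant in Proposition \ref{p:cover}(ii). We first show that
\begin{equation}\label{e:half}
\PP_{m,\oo}[\cS\le Ct_*(m)]\ge1/2\qquad\text{for all }m>0\text{ and }\oo\in V.
\end{equation}
If $m<2\rho_0$, then Lemma \ref{l:gap} gives $t_{\mathrm{cov}}\le Ct_*(m)$, and the planted particle alone suffices. If $m\ge2\rho_0$, Theorem \ref{t:doubling} provides $t\le Ct_*(m)$ with $\rho_0(1+F(t))\le m$. Then \eqref{e:half} follows from Propositions \ref{p:cover}(ii) and \ref{p:wake}.

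Now let $i\ge1$. Split the unplanted particles into $i$ independent families of mean size $m/i$. Pair them with $i$ consecutive segments of the planted walk, each of length $\lfloor Ct_*(m/i)\rfloor$. By \eqref{e:half}, each pair infects all of $V$ with conditional probability at least $1/2$ given the earlier pairs. By Theorem \ref{t:doubling}, $t_*(m/i)\le Ci^Ct_*(m)$. Hence $\PP_{m,\oo}[\cS>Ci^Ct_*(m)]\le2^{-i}$, with a new value of $C$. This is \eqref{e:upper}.
\end{proof}

The rest of this section proves Proposition \ref{p:wake}. We compare the epidemic with an undirected model built in three stages. First, a small proportion of the particles is tied into groups of a large constant size. Second, independent edges between the groups produce clusters, most of which are large enough to mark out traps. Third, further edges merge these clusters, because the bound on $B(t)$ limits the number of traps with a given flux.

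Lemma \ref{l:compare} concerns only one target, and a plain union bound over targets would be too wasteful. Instead we consider the first unwoken particle in a random order. The resulting sum is controlled by the expected number of clusters (\S\ref{s:conclusion}).

\subsection{Kernels and typical vertices}

Put $\rho:=m/(1+F(t))$. We assume throughout that $\rho$ is large, and $o(1)$ denotes a quantity which tends to $0$ as $\rho\to\infty$, uniformly in all other data. Fix
\[
\alpha:=10^{-9},\qquad k:=10^{12},\qquad p:=1/(48k).
\]
Let $\beta>0$ be an absolute constant small enough for the finitely many exponential estimates below. Write $\mu:=m\pi$ and $\kappa:=m\,\Cp_t$. Lemma \ref{l:cap} gives $\kappa\ge\rho/7$ and $\mu\{\kappa\le s\}\le4se^{Cs/\rho}$. Consequently
\[
\Theta:=\sum_v\mu(v)e^{-\beta\kappa(v)}=o(1).
\]

Let $Q:=\frac1{t+1}\sum_{s=0}^tP^s$, and define the symmetric kernels
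\[
g(x,y):=\frac{Q(x,y)}{\mu(y)},\qquad h(x,y):=\frac1{(t+1)\mu(y)}\sum_{s=0}^{3t}P^s(x,y).
\]
Then $\sum_yg(x,y)\mu(y)=1$ and $\sum_yh(x,y)\mu(y)\le3$. In each of $Q,Q^2,Q^3$, every power of $P$ has coefficient at most $1/(t+1)$. So, with convolution taken with respect to $\mu$,
\begin{equation}\label{e:conv}
g\le h,\qquad g*g\le h,\qquad g*g*g\le h .
\end{equation}

Let $\Xi$ be the set of unplanted particles, which we call \emph{nodes}. A node appearing as the argument of a function on $V$, or in a hitting time, stands for its initial position. For $D\subseteq\Xi$ write $hD(v):=\sum_{y\in D}h(v,y)$, and define $gD$ in the same way. The strong Markov property at $T_D$ gives
\begin{equation}\label{e:maxp}
hD(v)\le\Pr_v[T_D\le3t]\,\max_{y\in D}hD(y).
\end{equation}
The same argument gives $h(x,y)\le h(y,y)\le3g(y,y)$. Since $Q\le eR_t$ entrywise, it follows that
\begin{equation}\label{e:hbound}
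h(x,y)\le9/\max\{\kappa(x),\kappa(y)\}.
\end{equation}
We also have
\begin{equation}\label{e:fluxQ}
m\Phi_t(A)\le2\sum_{v\in A,\,v'\notin A}\mu(v)g(v,v')\mu(v'),
\end{equation}
because $I-R_t\le2(I-Q)$ as quadratic forms. To see this, consider an eigenvalue $\gamma$ of $I-P$. If $\gamma\le1$, average the inequality $1-(1-\gamma)^s\ge\frac st\cdot\frac{t\gamma}{1+t\gamma}$ over $0\le s\le t$. If $\gamma>1$, the corresponding eigenvalue of $Q$ is at most $1/2$.

Split $\Xi$ into independent Poisson processes $\Xi_1,\dots,\Xi_k$ of intensity $\mu/k$. Call $v\in V$ \emph{typical} if
\[
g\Xi_i(v)\ge\frac1{2k}\quad\text{and}\quad h\Xi_i(v)\le\frac4k\qquad\text{for all }i\le k .
\]
These are Poisson sums with means $1/k$ and at most $3/k$, and with summands at most $9/\kappa(v)$. By Chernoff's bound, $v$ is atypical with probability at most $2ke^{-\beta\kappa(v)}$. This remains true if an extra node is added at $v$. By the Mecke formula and Markov's inequality, with probability $1-o(1)$,
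\begin{equation}\label{e:good}
\text{all nodes are at typical vertices,}\qquad\mu\{\text{atypical vertices}\}+\sum_{x\in\Xi}e^{-\beta\kappa(x)}\le\sqrt\Theta .
\end{equation}
From now on we condition on $\Xi_1,\dots,\Xi_k$ and assume \eqref{e:good}. By \eqref{e:maxp}, $h\Xi\le4$ on all of $V$.

\subsection{Comparison with an undirected model}

We use only the first $3t$ steps of each node. Let $\Omega\subseteq\Xi$ be the set of nodes met by the planted particle in its $3j_0t$ steps. Order $\Xi$ uniformly at random, and let $\Omega_y$ consist of $\Omega$ and the nodes which precede $y$. If $y$ is the first unwoken node, then $\Omega_y\not\to y$. Hence
\begin{equation}\label{e:first}
\PP[\text{some node is not woken}]\le\sum_{y\in\Xi}\PP[\Omega_y\not\to y].
\end{equation}
We make three replacements, conditionally on $\Omega$ and on the order. The resulting model is independent of both.

\medskip\noindent\emph{First replacement.} Since $1-q\le e^{-q}$, Lemma \ref{l:compare}(i) allows us to replace the single walk of each node by three independent families of walks, each of size $\Pois(1/3)$. One such family from $x$ misses a set $D$ with probability $\exp(-\frac13\Pr_x[T_D\le3t])$.

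\medskip\noindent\emph{Second replacement.} For $y_1\in\Xi_1,\dots,y_k\in\Xi_k$, give the hyperedge $\{y_1,\dots,y_k\}$ the intensity
\[
\Lambda(\{y_1,\dots,y_k\}):=\frac pk\sum_{v\text{ typical}}\mu(v)\prod_{i=1}^k\frac{g(v,y_i)}{g\Xi_i(v)} .
\]
By \eqref{e:conv}, the hyperedges containing two distinct nodes $x,y$ have total intensity at most $4pk\,h(x,y)$. So by \eqref{e:maxp}, for $D\not\ni x$,
\[
\Lambda\{e:x\in e,\ e\cap D\ne\emptyset\}\le4pk\,hD(x)\le16pk\Pr_x[T_D\le3t]=\tfrac13\Pr_x[T_D\le3t].
\]
Lemma \ref{l:compare}(ii) allows us to replace the first families by these hyperedges. Let $U_0$ be the set of nodes which they cover. We call the connected components that they form in $U_0$ \emph{groups}. Every group has at least $k$ nodes.

For each node $x$, \eqref{e:hbound} and \eqref{e:good} give $\sum_{v\text{ typical}}\mu(v)g(v,x)\ge3/4$. Hence $\Lambda\{e:x\in e\}\in[3p/16,2p]$, and $\PP[x\in U_0]\in[p/6,2p]$. For fixed $i$, the events $\{x\in U_0\}$ with $x\in\Xi_i$ are independent. Apply Chernoff's bound in each class $\Xi_i$ and sum over $i$. For every typical $v$ we obtain
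\begin{equation}\label{e:U0}
\PP[gU_0(v)<p/24]\le ke^{-\beta\kappa(v)},\qquad\PP[hU_0(v)>16p]\le ke^{-\beta\kappa(v)} .
\end{equation}
Let $\cG$ be the event that $hU_0(x)\le16p$ for all $x\in\Xi$. By \eqref{e:good} and \eqref{e:U0}, $\PP[\cG]\ge1/2$. On $\cG$ we have $hU_0\le16p$ on all of $V$, by \eqref{e:maxp}. Both $\cG$ and $\{\Omega_y\not\to y\}$ are decreasing in the set of hyperedges. So Harris' inequality gives
\begin{equation}\label{e:harris}
\PP[\Omega_y\not\to y]\le2\,\PP[\Omega_y\not\to y,\ \cG].
\end{equation}

\medskip\noindent\emph{Third replacement.} Condition on the hyperedges and assume $\cG$. Put $w(x,y):=h(x,y)/(96p)$ for $x,y\in U_0$, and extend $w$ additively to pairs of sets. By \eqref{e:maxp}, for $x\in U_0$ and $D\subseteq U_0$,
\begin{equation}\label{e:w}
w(x,D)\le\tfrac16\Pr_x[T_D\le3t].
\end{equation}
Lemma \ref{l:compare}(ii) allows us to replace the second families by two independent \emph{rounds} of undirected edges. In each round, each pair $\{x,y\}\subseteq U_0$ is joined independently with probability $1-e^{-w(x,y)}$. The third families remain as walks.

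\subsection{The first round}

By a \emph{cluster} we mean a component of $U_0$ under the hyperedges and the edges of the first round. Call a set $H\subseteq U_0$ \emph{leaky} if $w(H,U_0\setminus H)>\alpha|H|$. Let $U$ be the union of the clusters which are not leaky, and let
\[
W:=\{v\in V:gU(v)<p/48\}.
\]

\begin{lem}\label{l:leaky}
For every typical $v$ we have $\PP[\cG,\ v\in W]\le(k+1)e^{-\beta\kappa(v)}$. Consequently $\E[\one_\cG\,\mu(W)]=o(1)$.
\end{lem}

\begin{proof}
Condition on the hyperedges and assume $\cG$. We first show that for every collection $\mathcal A$ of groups,
\begin{equation}\label{e:sparse}
\PP[\text{all groups in $\mathcal A$ lie in leaky clusters}]\le\prod_{\Gamma\in\mathcal A}e^{-\alpha|\Gamma|/8}.
\end{equation}
Consider trees whose vertices are groups. Give a tree the weight $\prod w(\Gamma,\Gamma')\prod e^{-\alpha|\Gamma|/4}$, where the first product is over its edges and the second is over its vertices. Let $Z_d(\Gamma)$ be the total weight of the trees rooted at $\Gamma$ with depth at most $d$. Then $Z_0\le\alpha$. If $Z_d\le\alpha$, then \eqref{e:w} gives
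\[
Z_{d+1}(\Gamma)\le e^{-\alpha|\Gamma|/4}\prod_{\Gamma'\ne\Gamma}\big(1+\alpha w(\Gamma,\Gamma')\big)\le e^{-\alpha|\Gamma|/12}\le\alpha .
\]
So the trees rooted at any given group have total weight at most $\alpha$.

On the event in \eqref{e:sparse}, choose in each cluster which meets $\mathcal A$ a spanning tree of open edges, rooted at a member of $\mathcal A$. This gives a family of disjoint trees which covers $\mathcal A$, such that the node set of each tree is leaky. Fix such a family, and let $N$ be its total number of nodes. The pairs leaving the node sets of its trees have total $w$-weight at least $\alpha N/2$, since each is counted at most twice. All of them must be closed, and the tree edges must be open. This has probability at most $e^{-\alpha N/2}\prod w(\Gamma,\Gamma')$. That in turn is at most $\prod_{\Gamma\in\mathcal A}e^{-\alpha|\Gamma|/4}$ times the product of the weights of the trees. Summing over the set of roots and over the trees gives $\prod_{\Gamma\in\mathcal A}(1+\alpha)e^{-\alpha|\Gamma|/4}$, which proves \eqref{e:sparse}.

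Let $\theta:=\alpha\kappa(v)/144$. By \eqref{e:hbound}, $\theta\,g\Gamma(v)\le\alpha|\Gamma|/16$ for each group $\Gamma$. Write $e^{\theta g(U_0\setminus U)(v)}=\prod_\Gamma\big(1+\one\{\Gamma\not\subseteq U\}(e^{\theta g\Gamma(v)}-1)\big)$. Expanding the product and using \eqref{e:sparse},
\[
\E\,e^{\theta g(U_0\setminus U)(v)}\le\prod_\Gamma\Big(1+e^{-\alpha|\Gamma|/8}\big(e^{\theta g\Gamma(v)}-1\big)\Big)\le\exp\big(\theta e^{-\alpha k/16}gU_0(v)\big)\le e^{\theta p/96}.
\]
Thus $g(U_0\setminus U)(v)\ge p/48$ with probability at most $e^{-\theta p/96}\le e^{-\beta\kappa(v)}$. Together with \eqref{e:U0} this proves the first assertion. The second follows from it and \eqref{e:good}.
\end{proof}

\subsection{The second round}

Join the clusters contained in $U$ by those edges of the second round which have both ends in $U$. Call the resulting components \emph{blocks}, and let $J$ be their number.

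\begin{lem}\label{l:blocks}
$\E[\one_\cG\,(J-1)_+]=o(1)$.
\end{lem}

\begin{proof}
Condition on the hyperedges and on the first round, and assume $\cG$ and $U\ne\emptyset$. We apply Lemma \ref{l:components} to the graph whose vertices are the clusters in $U$, with weights $w$. We claim that
\begin{equation}\label{e:nL}
n(L)\le e^{CL/\rho}+17\mu(W)\qquad\text{for all }L\ge1 .
\end{equation}
Given \eqref{e:nL}, Lemma \ref{l:components} bounds the conditional expectation of $J-1$ by $C\mu(W)+o(1)$, and Lemma \ref{l:leaky} finishes the proof.

For $D\subseteq U$ put $f_D:=gD/p$, so that $\sum_v\mu(v)f_D(v)=|D|/p$. We have $f_U\le16$ everywhere and $f_U\ge1/48$ outside $W$. Let $A$ be a nonempty union of clusters in $U$, and put $\bar A:=U\setminus A$. None of these clusters is leaky, so $w(A,\bar A)\le\alpha|A|$. Define
\[
A^*:=\{v\in V\setminus W:f_A(v)>f_U(v)/2\},\qquad
\epsilon_A:=\sum_{v\in W}\mu(v)\big(Q(v,A^*)+f_A(v)\big).
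\]
Then $f_A\ge1/96$ on $A^*$, and $f_{\bar A}\ge1/96$ outside $A^*\cup W$. By \eqref{e:fluxQ} and the bound $g*g*g\le h$,
\begin{align}
\tfrac12m\Phi_t(A^*)&\le96^2\sum_{v,v'}\mu(v)f_A(v)g(v,v')f_{\bar A}(v')\mu(v')+\epsilon_A\nonumber\\
&\le96^3\,w(A,\bar A)/p+\epsilon_A .\label{e:Astar1}
\end{align}
Similarly, split $\sum_v\mu(v)f_A(v)$ over $A^*$, $W$ and the remaining vertices. Using $g*g\le h$,
\begin{align}
|A|/p&\le16\mu(A^*)+\epsilon_A+96\sum_v\mu(v)f_A(v)f_{\bar A}(v)\nonumber\\
&\le16\mu(A^*)+\epsilon_A+96^2\,w(A,\bar A)/p .\label{e:Astar2}
\end{align}
Suppose that $\epsilon_A\le1$, and write $z:=|A|/p\ge k/p$. Since $96^3\alpha<10^{-3}$, \eqref{e:Astar2} gives $\mu(A^*)\ge z/17$, and \eqref{e:Astar1} gives $m\Phi_t(A^*)\le z/136$. Hence $A^*$ is a $t$-trap.

Now let $A_1,A_2,\dots$ be disjoint nonempty unions of clusters in $U$, each with $w(A_i,\bar A_i)\le L$. The sets $A_i^*$ are disjoint, and so $\sum_i\epsilon_{A_i}\le17\mu(W)$. Thus at most $17\mu(W)$ indices have $\epsilon_{A_i}>1$. The other indices give disjoint $t$-traps, whose fluxes are at most $CL/m$ by \eqref{e:Astar1}. By the definition of $B(t)$, there are at most $e^{CLB(t)/m}\le e^{CL/\rho}$ of them. This proves \eqref{e:nL}.
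\end{proof}

\subsection{Proof of Proposition \ref{p:wake}}\label{s:conclusion}

Let $U_y$ be the union of the blocks which meet $\Omega_y$. Every node of $U_y$ is reachable from $\Omega_y$. By \eqref{e:maxp} and \eqref{e:hbound}, $\Pr_x[T_y\le3t]\ge\kappa(y)g(x,y)/9$. So, given everything except the third families, the probability of $\Omega_y\not\to y$ is at most $\exp(-\kappa(y)\,gU_y(y)/27)$.

If $gU_y(y)\ge p/96$, this is at most $e^{-\beta\kappa(y)}$. Otherwise, either $y\in W$ or $g(U\setminus U_y)(y)\ge p/96$. Thus \eqref{e:first} and \eqref{e:harris} give
\begin{equation}\label{e:total}
\PP[\text{some node is not woken}]\le2\sum_{y\in\Xi}\Big(e^{-\beta\kappa(y)}+\PP[\cG,\,y\in W]+\frac{96}p\,\E\big[\one_\cG\,g(U\setminus U_y)(y)\big]\Big).
\end{equation}
The first two terms contribute $o(1)$ in total, by \eqref{e:good} and Lemma \ref{l:leaky}.

For the third term, note that a block $H$ lies outside $U_y$ only if it misses $\Omega$ and none of its nodes precedes $y$. The random order has the latter property with probability at most $1/|H|$. Moreover $\sum_{y\in\Xi}gH(y)=\sum_{x\in H}g\Xi(x)\le4|H|$. Therefore
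\begin{align}
\sum_{y\in\Xi}\E\big[\one_\cG\,g(U\setminus U_y)(y)\big]&\le4\,\E\big[\one_\cG\,\#\{\text{blocks which miss }\Omega\}\big]\nonumber\\
&\le4\,\E[\one_\cG(J-1)_+]+4\,\PP[\cG,\ \Omega\cap U=\emptyset].\label{e:count}
\end{align}

It remains to show that the planted particle meets $U$. Suppose that $\cG$ holds and $\mu(W)\le1$. For every $v\in V$, \eqref{e:conv} and \eqref{e:hbound} give
\[
hU(v)\ge\sum_{v'}g(v,v')\mu(v')\,gU(v')\ge\frac p{48}\Big(1-\frac{9\mu(W)}{\kappa(v)}\Big)\ge\frac p{96}.
\]
So $\Pr_v[T_U\le3t]\ge1/1536$ for every $v$, by \eqref{e:maxp}. The planted walk is independent of $U$. By the Markov property and Lemma \ref{l:leaky},
\[
\PP[\cG,\ \Omega\cap U=\emptyset]\le(1-1/1536)^{j_0}+o(1).
\]
Choose $j_0$ so that $(768/p)(1-1/1536)^{j_0}\le1/8$. By \eqref{e:count} and Lemma \ref{l:blocks}, the right side of \eqref{e:total} is at most $1/8+o(1)$. The event \eqref{e:good} fails with probability $o(1)$. Hence the total probability of failure is at most $1/4$ once $\rho$ exceeds an absolute constant $\rho_0$. \qed

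\appendix
\section{Proof of Corollary \ref{c:cover}}

Let $\chi$ be the edge-connectivity of $G$. Recall that $\cE(f)=\frac1{2|E|}\sum_{\{x,y\}\in E}(f(x)-f(y))^2$. We first show that
\begin{equation}\label{e:BM}
B(t)\le CM(t)+\frac{C|E|\log n}{\chi t}.
\end{equation}
Let $A_1,\dots,A_k$ be disjoint $t$-traps with fluxes at most $s$, where $k\ge2$, and put $f_i:=R_t\one_{A_i}$. Each $f_i$ is at least $7/8$ somewhere on $A_i$, and at most $1/8$ somewhere on another trap.

Suppose that some $f_i$ takes no value in $[\frac23,\frac34]$. Then it changes by at least $1/12$ along each of at least $\chi$ edges. So \eqref{e:flux} gives $s\ge ct\chi/|E|$, and we use $k\le n$.

Otherwise choose $v_i$ with $f_i(v_i)\in[\frac23,\frac34]$, and let $u_i:=\min\{(f_i-\frac12)_+,1-f_i\}$. Then $u_i(v_i)\ge1/6$, and $u_i(v_j)=0$ for $j\ne i$. Also $\|u_i\|_t^2\le s$ by \eqref{e:flux}. Now \eqref{e:rkhs} and Sudakov's minoration give $M(t)\ge c(\log k)/s$. This proves \eqref{e:BM}.

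More than $n/2$ vertices have $\pi(v)\le2/n$, and for these $\|\one_{\{v\}}\|_t^2\le4t/n$. The same two tools give $M(t)\ge c\,n(\log n)/t$. With \eqref{e:BM}, this shows that $B(t)\le CaM(t)$.

Let $t:=1+\lceil4\E_{m,\pi}[\cD]\rceil$. As in the proof of \eqref{e:lower}, an $(m+2,t)$-cloud covers $V$ with probability at least $1/2$. Proposition \ref{p:cover}(i) then gives $F(t)\le Cam$. Theorem \ref{t:doubling} gives $t_*(m)\le Ca^Ct$, and the first bound follows from Theorem \ref{t:main}.

For the second bound, fix $t\ge1$ and a function $f$, and let $q:=\lceil\sqrt t\rceil$. If $x$ and $y$ are at distance at most $q$, then $(f(x)-f(y))^2\le2q|E|\,\cE(f)$. If $n\le q$, this applies to all pairs. If $n>q$, each $x$ lies in a connected set of $q$ vertices, and this set contains some $y$ with $f(y)^2\le2|E|\,\|f\|^2/q$. In both cases \eqref{e:rkhs} shows that all increments of $\eta^t$ have variance at most $C|E|/\sqrt t$. Hence $M(t)\le C|E|(\log n)/\sqrt t$. By \eqref{e:BM} the same bound holds for $F(t)$, which gives the estimate on $t_*(m)$. \qed

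\end{document}
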